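# Martin Functions of Bloch Curves and Almost Periodicity in the Periodic KP-I Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every global smooth solution of the KP-I equation on a rectangular torus with real analytic initial data approaches almost periodic solutions as $t\to\pm\infty$. For generic data the solution is itself almost periodic. There is no smallness assumption and no arithmetic condition on the periods. The proof takes place on the upper half of the Bloch curve. Its Martin function satisfies a condition of Widom type, the Bloch function has a canonical character automorphic normalization, and the character moves linearly in time.

## 1. Introduction

Widom [W] determined the Riemann surfaces on which every character is carried by a bounded analytic function, and Pommerenke [P] restated his condition in terms of Fuchsian groups. Sodin and Yuditskii [SY] made this a method in dynamics: an operator is encoded by a character, and an isospectral evolution becomes a translation on a compact group. For differential operators the Green function gives way to the Martin function. Kheifets and Yuditskii [KY] showed that in a regular Denjoy domain the corresponding Hardy spaces are all nontrivial exactly when the Martin function has two properties: (A) its critical points satisfy the Blaschke condition, and (B) it grows linearly at infinity.

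Denjoy domains come from self-adjoint operators in one variable. We apply these ideas to a problem in two space variables, the KP-I equation
$$u_t+u_{xxx}-6uu_x-3\partial_x^{-1}u_{yy}=0,\qquad (x,y)\in\mathbb T^2=\mathbb R/2\pi\mathbb Z\times\mathbb R/\ell\mathbb Z. \tag{1.1}$$
Here $u$ is real and has zero mean in $x$. We put $\omega=2\pi/\ell$.

For KP-II, where the last term has the opposite sign, the periodic problem was integrated by Krichever [K]. Feldman, Knörrer and Trubowitz [FKT] proved that its real analytic solutions are almost periodic in time. Both works use the fact that the double points of the unperturbed spectral curve are isolated.

For KP-I these points are $m/2+n\omega/(2m)$, and they are dense in the real line. Krichever and Novikov [KN, §7] count the question of in what sense periodic KP-I fails to be integrable among the most important unsolved problems on two-dimensional integrable systems. Real finite-gap solutions are classified in [DN], and the persistence of small one- and two-gap solutions is proved in [LYY]. For the Cauchy problem see [C, IK, BR]. We know of no earlier description of the long-time behaviour of general solutions, even small ones.

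We now fix notation. The measure on $\mathbb T^2$ is normalized, $e_{mn}=e^{i(mx+n\omega y)}$, $D=-i\partial_x$ and $D_y=-i\partial_y$. For $\eta>0$ let $\mathcal A_\eta$ be the Banach space of real functions with zero mean in $x$ and
$$\|u\|_\eta=\sum e^{\eta(|m|+|n|)}|\hat u(m,n)|<\infty .$$
A Bloch solution of $i\Psi_y=-\Psi_{xx}+u\Psi$ has the form $\Psi=e^{ikx-iEy}\varphi$, where $\varphi$ is a function on $\mathbb T^2$ and
$$H(k)\varphi=E\varphi,\qquad H(k)=D_y+(D+k)^2+u .$$
For $\operatorname{Im}k>0$ we have $|n\omega+(m+k)^2|\ge c(|m|+|n|^{1/2})-C$, locally uniformly in $k$. So $H(k)$ is a holomorphic family with compact resolvent, and its root functions are smooth.

**Definition 1.1.** The *upper Bloch curve* of $u$ is
$$\mathcal X=\{(z,w)=(e^{2\pi ik},e^{-i\ell E}):\ \operatorname{Im}k>0,\ E\in\operatorname{spec}H(k)\}.$$
We call $w$ a *multiplier*, and say that the point $(z,w)$ lies *over* $k$.

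**Proposition 1.2.** *Let $u\in\mathcal A_\eta$. Then $\mathcal X$ is an analytic curve, and its normalization $\Omega$ is connected. There is $B$ such that for $\operatorname{Im}k>B$ the eigenvalues of $H(k)$ are simple and equal to $E(k+m)+n\omega$, $m,n\in\mathbb Z$, where $E$ is holomorphic and*
$$|E(k)-k^2|\le C/\operatorname{Im}k. \tag{1.2}$$
*Thus the part of $\Omega$ where $\operatorname{Im}k>B$ is a half plane with coordinate $k$. The values of $k$ for which $H(k)$ has a multiple eigenvalue form a discrete $1$-periodic subset of $\mathbb C_+$.*

We call these values *critical*. Let $k_j$ represent them modulo $1$, and let $\nu_j$ be the order of the zero at $k_j$ of the discriminant of the colliding multipliers.

**Theorem 1.3.** *For every $u\in\mathcal A_\eta$,*
$$\sum_j\nu_j\operatorname{Im}k_j<\infty. \tag{A}$$

Our main result is the following.

**Theorem 1.4.** *Let $\ell,\eta>0$, and let $u\in C^\infty(\mathbb R\times\mathbb T^2)$ solve (1.1) with $u(0)\in\mathcal A_\eta$.*

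*(i) There are Bohr almost periodic functions $u_\pm:\mathbb R\to L^2(\mathbb T^2)$, which solve (1.1) in distributions, such that*
$$\|u(t)-u_\pm(t)\|\to0\qquad\text{as } t\to\pm\infty.$$

*(ii) If the upper Bloch curve of $u(0)$ is nonsingular, then $u$ is almost periodic. More precisely, $u(t)$ is a continuous function of a character $\alpha_t=\alpha_0e^{it\theta}$ of $\pi_1(\Omega)$, defined on the closure of this linear orbit.*

*(iii) The data with nonsingular upper Bloch curve form a dense $G_\delta$ subset of $\mathcal A_\eta$.*

**Remark 1.5.** Ionescu and Kenig [IK, Theorems 9.1.1 and 9.5.1] proved that every smooth datum with zero mean in $x$ has a unique global smooth solution. They state this for the square torus, which is $\ell=2\pi\sqrt3$ in our normalization. Our proof does not depend on $\ell$, so we take existence as a hypothesis.

The second energy $\sum(m^2+n^2/m^2)^2|\hat u|^2$ is known to stay bounded [C, IK]. This bound makes the orbit precompact in $C(\mathbb T^2)$ and in the energy space, so it upgrades (i) and (ii) to these norms. It is not used below.

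**Remark 1.6.** The function $\operatorname{Im}k$ is a Martin function of $\Omega$ (Remark 4.4). Theorem 1.3 gives for it condition (A) of [KY], and the half plane in Proposition 1.2 plays the role of (B). We do not need the Direct Cauchy Theorem, on which [SY] relies. A sum over the sheets of $\Omega$ replaces it.

**Remark 1.7.** Analyticity enters through the Gaussian decay in Lemma 3.2. We make no claim about data that are only $C^\infty$.

Section 2 reduces the spectral problem at height $b$ to a matrix of size $O(\log(1/b))$. Section 3 proves (A). The character is constructed in Section 4, and Theorem 1.4 is proved in Section 5. Two standard a priori bounds are proved in the Appendix.

## 2. Preliminaries

In Sections 2–4, constants depend only on $\ell$, $\eta$ and a bound for $\|u\|_\eta$. We write $k=a+ih$, and $b>0$ is a sufficiently small number.

The first lemma is an abstract form of the elimination of nonresonant terms used by Hou and You [HY]. All objects in it may depend on $k$.

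**Lemma 2.1.** *Let $H_0$ be a closed operator and $\mathcal B$ a Banach algebra of operators whose norm dominates the operator norm. Let $\mathcal E$ be a projection in $\mathcal B$ with $\|\mathcal E\|,\|1-\mathcal E\|\le1$. Let $J:\mathcal E\mathcal B\to\mathcal B$ be linear, $\|J\|\le\kappa$, and suppose that $JY$ preserves the domain of $H_0$ and $[H_0,JY]=Y$. If $V\in\mathcal B$ and $\kappa\|V\|\le1/100$, then there are $X,Z\in\mathcal B$ with*
$$e^{-X}(H_0+V)e^X=H_0+Z,\quad \mathcal EZ=0,\quad\|X\|\le2\kappa\|V\|,\quad\|Z-(1-\mathcal E)V\|\le13\kappa\|V\|^2 .$$

*Proof.* For $X=JY$ the left side equals $H_0+Y+V+q$, where
$$q=\int_0^1(e^{-sX}Ye^{sX}-Y)\,ds+e^{-X}Ve^X-V .$$
If $\|Y\|\le2\|V\|$, then $\|q\|\le3(e^{2\|X\|}-1)\|V\|\le13\kappa\|V\|^2$. Estimating the power series termwise gives Lipschitz constants at most $1/5$ in $Y$ and in $V$. So the iteration
$$Y\mapsto-\mathcal E(V+q), \tag{2.1}$$
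started at $0$, converges. Take $Z=(1-\mathcal E)(V+q)$. ∎

We use matrices $X_{mm'}(y,k)$ in the basis $e^{imx}$, holomorphic in $k$ in a given domain. Let $\mathcal B_\eta$ be the algebra with the norm
$$\sum_{j,n}e^{\eta(|j|+|n|)}\sup_{m,k}|\hat X_{m+j,m}(n,k)|,$$
where the hat denotes Fourier coefficients in $y$. Commutation with $D_y+(D+k)^2$ multiplies $\hat X_{mm'}(n,k)$ by
$$n\omega+m^2-m'^2+2k(m-m'). \tag{2.2}$$
In each application it suffices to check $[H_0,JY]=Y$ between trigonometric polynomials. They form a core for $H_0$ and $H_0^*$, so the condition on domains follows.

**Large $\operatorname{Im}k$.** Work in $\operatorname{Im}k>h_0\ge B$, and let $\mathcal E$ keep the entries with $m\ne m'$. Then $\kappa=1/(2h_0)$ and $(1-\mathcal E)u=0$. For large $B\ge10+50\|u\|_\eta$, Lemma 2.1 conjugates $H(k)$ to the direct sum of the scalar operators
$$D_y+(m+k)^2+Z_m(y,k),\qquad |Z_m|\le C/h_0\le\min(1,\omega/4).$$
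Since $H(k+m)=e^{-imx}H(k)e^{imx}$, this gives the part of Proposition 1.2 concerning $\operatorname{Im}k>B$. It also shows that the rank one spectral projections are uniformly bounded there.

**Bounded $k$.** Put $d(m,m')=|m-m'|+|m^2-m'^2|$. For $m\ne m'$ we have $d(m,m')\ge2\max(|m|,|m'|)$.

**Lemma 2.2.** *In the disc $|k|<4B$ there are $W^{\pm1},R\in\mathcal B_\eta$ such that*
$$W^{-1}H(k)W=D_y+A,\qquad A=(D+k)^2+R(y,k).$$
*For real $k$, $W$ is unitary and $R$ is Hermitian. Moreover, for some $\tau>0$,*
$$\|W^{\pm1}\|\le e^{C|h|},\quad \|R\|\le B/4,\quad\|\operatorname{Im}R\|\le|h|/4,\quad|R_{mm'}|\le Ce^{-2\tau d(m,m')}, \tag{2.3}$$
*where the norms are operator norms.*

*Proof.* Work in $|k|<5B$, and let $\mathcal E$ keep the coefficients with
$$|n\omega+m^2-m'^2|\ge K(1+|m-m'|),\qquad K\ge10B.$$
By (2.2) we may take $\kappa=1/K$. Put $W=e^X$ and $R=Z$. For real $k$ the iteration (2.1) keeps $Y$ Hermitian and $X$ skew-Hermitian.

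The matrix $(1-\mathcal E)u$ does not depend on $k$, and $R$ differs from it by $O(1/K)$. For large $K$, Cauchy's estimate gives $\|\partial_kR\|\le1/4$ and $\|\partial_kX\|\le C$ in $|k|<4B$. The first three bounds follow. The coefficients of $R$ vanish unless $|m^2-m'^2|\le\omega|n|+K(1+|m-m'|)$, and this gives the last bound. ∎

For finite $I\subset\mathbb Z$, let $A_I$ be the compression of $A$ to $\ell^2(I)$. Let $U_I(k)$ be the monodromy matrix of $iv'=A_Iv$ over the period $\ell$. It is unitary for real $k$. Since $(\|v\|^2)'=2\langle(\operatorname{Im}A_I)v,v\rangle$,
$$\|U_I^{\pm1}\|\le\exp\big(C|h|(1+\max_I|m|)\big). \tag{2.4}$$
At $k=iB$, each annulus
$$\big|\ell^{-1}\log|w|-2Bm\big|\le B/4,\qquad m\in I, \tag{2.5}$$
contains exactly one eigenvalue of $U_I$. Indeed, the spectrum of a perturbed normal operator lies within the norm of the perturbation from the unperturbed spectrum, and we may deform $R$ linearly to zero.

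**Splitting into blocks.** Let
$$\mathcal D_b=\{|k|<4B,\ \operatorname{Im}k>b\},\qquad L=\lceil4\tau^{-1}\log(1/b)\rceil.$$
Divide $\mathbb Z$ into the *low* block $I_0=[-L,L]$ and the *high* blocks $\{m\}$, $|m|>L$. Let $d(I,I')$ be the quotient metric obtained from $d$ by collapsing $I_0$ to a point. Block matrices, continuous in $y$ and holomorphic in $\mathcal D_b$, form a Banach algebra with the norm
$$\|X\|=\sum_{I,I'}e^{\tau d(I,I')}\sup_{y,k}\|X_{II'}\|. \tag{2.6}$$
Write $A=A^0+V$, where $A^0$ is the block diagonal part. By (2.3), $\|V\|\le Ce^{-\tau L}\le b^3$.

The spectrum of $\operatorname{Im}A_I$ lies within $h/4$ of the interval $2h(a+\operatorname{conv}I)$. Hence, for different blocks $I,I'$, the propagator of
$$D_yX_{II'}+A_IX_{II'}-X_{II'}A_{I'}=Y_{II'}$$
contracts at the rate $e^{-h|y|}$ in one of the two directions. So this equation has a unique periodic solution, and $\sup\|X_{II'}\|\le b^{-1}\sup\|Y_{II'}\|$. Lemma 2.1, with $\mathcal E$ the off-diagonal part, gives
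$$e^{-X}(D_y+A)e^X=D_y+A^0+Z,\qquad\|X\|\le2b^2,\quad\|Z\|\le13b^5, \tag{2.7}$$
with $Z$ block diagonal.

Let $S(k)$ be the monodromy of the low block of $A^0+Z$. Its eigenvalues $w_i$, $|i|\le L$, are the *low multipliers*. Each high block gives one holomorphic *high multiplier* $w_m(k)$. A multiplier of the block $I$ satisfies
$$\operatorname{dist}\big(\ell^{-1}\log|w|,\ 2h(a+\operatorname{conv}I)\big)\le h/2. \tag{2.8}$$
Therefore only low multipliers can collide. Their discriminant
$$\delta(k)=\prod_{i\ne j}(w_i-w_j)$$
is holomorphic in $\mathcal D_b$, and its zeros are the critical values, with multiplicities $\nu_j$.

Let $\Pi$ denote the spectral projection of $H(k)$ at a simple eigenvalue. Over one period, the norm of an eigenfunction of the low block or of its adjoint varies by a factor at most $e^{CLh}$. For a high block this factor is $e^{Ch}$. Hence, for high and low multipliers respectively,
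$$\|\Pi\|\le e^{Ch},\qquad\|\Pi\|\le e^{CLh}\|\pi_i(S)\|,\quad\text{where }\ \pi_i(S)=\prod_{j\ne i}\frac{S-w_j}{w_i-w_j}. \tag{2.9}$$

*Proof of Proposition 1.2.* Over $\mathcal D_b$, the set $\mathcal X$ consists of the curve $\det(w-S(k))=0$ and the graphs of the $w_m$. By (2.8) these pieces are disjoint and locally finite. Every irreducible component of a piece covers $\mathcal D_b$, so it meets the connected part of $\Omega$ over $\operatorname{Im}k>B$. Finally, $\delta\ne0$ for $\operatorname{Im}k>B$. ∎

## 3. Condition (A)

Let $\Sigma_b=\{|\operatorname{Re}k|\le1,\ 2b\le\operatorname{Im}k\le16b\}$.

**Theorem 3.1.** *For small $b$,*
$$\sum_{4b\le\operatorname{Im}k_j\le8b}\nu_j\le Cb^{-3/20},\qquad\frac1b\int_{\Sigma_b}\ \sup_{P\text{ over }k}\log\|\Pi(P)\|\,d^2k\le Cb^{1/4}.$$

Summing the first inequality over dyadic $b$ gives Theorem 1.3.

We compare the problem with a finite system, which continues analytically across the real axis. Put
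$$N=\lceil b^{-1/20}\rceil,\qquad U=U_{[-N,N]},\qquad U_*=U_{\{L<|m|\le N\}}.$$
Let $V'$ be obtained from $V$ by replacing the rows and columns with $|m|>N$ by zeros. Let $V''$ be obtained from $V'$ by doing the same to the low rows and columns. The construction (2.7) applies to both, and we mark the resulting objects with primes. They too satisfy (2.8).

The eigenvalues of $U$ are those of $S'$ together with the $w'_m$, $L<|m|\le N$. The eigenvalues of $U_*$ are the $w''_m$, $L<|m|\le N$.

**Lemma 3.2.** *In $\mathcal D_b$ we have $\|S-S'\|\le e^{-cN^2}$. If in addition $h\le4/N$ and $L<|m|\le N$, then*
$$|w'_m-w''_m|\le Ce^{-\tau(m^2-L^2)}.$$

*Proof.* Suppose two of the perturbations, $V_1$ and $V_2$, differ only in rows and columns from a set $\Xi$ of blocks. Define $\|\cdot\|_\Xi$ as in (2.6), with $d(I,I')$ replaced by $\max\{d(I,I'),d(I,\Xi)\}$. The triangle inequality gives
$$\|XY\|_\Xi\le\min\{\|X\|\,\|Y\|_\Xi,\ \|X\|_\Xi\,\|Y\|\}.$$
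Also $\|V_1-V_2\|_\Xi=\|V_1-V_2\|\le b^3$. The maps $J$ and $\mathcal E$ act blockwise, so the termwise Lipschitz estimate of Lemma 2.1 holds in the new norm. By induction in (2.1), $\|Y_1-Y_2\|_\Xi\le2b^3$, and then $\|Z_1-Z_2\|_\Xi\le1$. Thus
$$\|(Z_1-Z_2)_{II}\|\le e^{-\tau d(I,\Xi)} .$$
Take $\Xi=\{|m|>N\}$, so that $d(I_0,\Xi)\ge N^2-L^2$. Then take $\Xi=\{I_0\}$, so that $d(\{m\},\Xi)\ge m^2-L^2$. Duhamel's formula finishes the proof. ∎

In $\mathcal D_b$ we have $|\delta|,|\delta'|\le e^{CL^3}$. At $iB$ the multipliers are separated as in (2.5), so both quantities are at least $e^{-CL^3}$ there. Hence
$$s=CL^3-\log|\delta|,\qquad s'=CL^3-\log|\delta'|$$
are nonnegative, superharmonic, and $O(L^3)$ at $iB$.

For $b<h\le1$, the harmonic measure of $\{|k|<3B,\ \operatorname{Im}k>h\}$ at $iB$ has density at least $c$ on $[-2,2]+ih$. This gives the first of the bounds
$$\int_{-2}^2(s+s')(a+ih)\,da\le CL^3,\qquad\|s+s'\|_{L^2(\Sigma_b)}\le CL^3b^{-1/2}. \tag{3.1}$$
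The second follows from the first and the weak Harnack inequality, applied on $O(1/b)$ discs of radius $b/4$.

The general lower bound for the discriminant of $U$ is of order $e^{-CN^3}$, which is too small to be compared with the error $e^{-cN^2}$. The next lemma removes this difficulty.

**Lemma 3.3.** *Outside a subset of $\Sigma_b$ of area at most $b^{10}$, we have $|\delta'|\ge\exp(-N^{9/5})$.*

*Proof.* Put $r=1/N$, fix $k_0\in[-1,1]$, and consider the full disc $|k-k_0|<4r$, with Green function $G_0$. By (2.4), $U^{\pm1}$ and $U_*^{\pm1}$ are bounded on it.

Let $\mathcal C$ be the normalization of the curve $\det(w-U(k))=0$ over this disc. It is a branched cover with $2N+1$ sheets. Let $G_{\mathcal C}$ be its Green function, taken to be zero between different components. On $\mathcal C$ put
$$s_1=C_1N-\log|\partial_w\det(w-U)|,\qquad s_2=C_1N-\log|\det(w-U_*)| .$$
Under each logarithm is a product of at most $2N$ bounded differences of multipliers. So for large $C_1$ both functions are nonnegative and superharmonic. We allow $s_2\equiv+\infty$ on a component.

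By (3.1) there is $k'$ with $\operatorname{Im}k'=r$, $|\operatorname{Re}k'-k_0|\le r$ and $s'(k')\le CL^3N$. By (2.8), multipliers of different blocks differ by at least $ch$. Call the sheets $w'_m$ with $|m|\ge N^{2/3}$ *far*. These facts and Lemma 3.2 give:

(a) $s_1\le CL^3N$ at every point over $k'$;

(b) $s_2\le CLN$ at the low points over $\Sigma_b$;

(c) $s_2\ge cN^{4/3}$ on the far sheets over the disc $|k-k'|\le r/2$.

Let $P$ be a low point with $k(P)\in\Sigma_b$ and $|k(P)-k_0|\le r$. Since the cover is proper,
$$\sum_{P'\text{ over }k'}G_{\mathcal C}(P,P')=G_0(k(P),k')\ge c_0 .$$
Consider the part of this sum over the far points $P'$ as a function on $\mathcal C$. It is harmonic outside the discs in (c), is at most $C$ on their boundaries, and vanishes on $\partial\mathcal C$. By (c) and the maximum principle, it is at most $Cs_2N^{-4/3}$ outside those discs. By (b), its value at $P$ is $O(LN^{-1/3})$. So the remaining $O(N^{2/3})$ points over $k'$, which we call *near*, satisfy
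$$\sum_{P'\text{ near}}G_{\mathcal C}(P,P')\ge c_0/2. \tag{3.2}$$

Let $\mathcal S$ be the set of $k\in\Sigma_b$ with $|k-k_0|<r$ over which some low point has $s_1>N^{7/4}$. It is relatively open. If it is nonempty, choose finitely many disjoint closed squares in $\mathcal S$, of total area $\epsilon\ge|\mathcal S|/2$, on which such a point can be chosen continuously. Lift the area measure of these squares to a measure $\mu$ on $\mathcal C$.

Since $G_{\mathcal C}\le G_0$, the Green potential $G_{\mathcal C}\mu$ is at most $C\epsilon\log(1/\epsilon)$. The maximum principle gives
$$s_1\ge\frac{N^{7/4}\,G_{\mathcal C}\mu}{C\epsilon\log(1/\epsilon)}\qquad\text{on }\mathcal C.$$
Sum this over the near points and use (a) and (3.2):
$$CL^3N^{5/3}\ge\frac{cN^{7/4}}{\log(1/\epsilon)} .$$
Thus $|\mathcal S|\le2\exp(-cN^{1/12}L^{-3})$, which is smaller than any power of $b$.

Now take $k\in\Sigma_b\setminus\mathcal S$ with $|k-k_0|<r$. In $\partial_w\det(w-U)$ at a low point, discard the at most $2N$ bounded factors coming from high multipliers. Multiplying over the low points gives $|\delta'|\ge\exp(-CLN^{7/4})$. Finally, $O(N)$ discs $|k-k_0|<r$ cover $\Sigma_b$. ∎

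*Proof of Theorem 3.1.* Call $k\in\Sigma_b$ *good* if the bound of Lemma 3.3 holds. At a good point, the inverse distances between the eigenvalues of $S'$ and the norms $\|\pi_i(S')\|$ are at most $\exp(2N^{9/5})$. By Lemma 3.2 and the Riesz formula, the eigenvalues and spectral projections of $S$ and $S'$ then differ by at most $e^{-cN^2}$. Hence at good points
$$\big|\log|\delta/\delta'|\big|\le b^{10},\qquad\max_i\log\|\pi_i(S)\|\le\min\{N^2,\ Q(k)+b\}, \tag{3.3}$$
where $Q=\max_i\log\|\pi_i(U)\|$. Here we used that $e^{X'(0,k)}=1+O(b^2)$ splits $S'$ off from $U$.

Everywhere in $\Sigma_b$, both left sides in (3.3) are at most $s+s'+CL^3$. By (3.1), their integrals over the exceptional set are $O(b^4)$.

The discriminant $\Delta$ of $U$ is holomorphic in $|k|<4B$. By (2.4) and (2.5), $|\Delta|\le e^{CN^3}$ and $|\Delta(iB)|\ge e^{-CN^3}$. By Jensen's formula it has at most $CN^3$ zeros in $|k|\le3B$. The zeros of $\delta'$ in $\Sigma_b$ are among them.

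Choose $0\le\chi\le1$ supported in $\Sigma_b$, equal to $1$ for $|a|\le1/2$, $4b\le h\le8b$, and with $|\nabla^2\chi|\le Cb^{-2}$. Then
$$\sum_{4b\le\operatorname{Im}k_j\le8b}\nu_j\le\frac1{2\pi}\int\log|\delta|\,\nabla^2\chi=\frac1{2\pi}\int\log|\delta'|\,\nabla^2\chi+O(b^2)\le CN^3 .$$
This is the first assertion.

For the second, let $a\in[-1,1]$ be at distance at least $2\sqrt b$ from the zeros of $\Delta$. Dividing out these zeros and applying Harnack's inequality gives $|\Delta|\ge e^{-CN^3L}$ in $|k-a|<\sqrt b$. In this disc $Q$ is therefore subharmonic and at most $CN^3L$. It vanishes on the real diameter, where $U$ is unitary. Hence
$$Q(a+ih)\le CN^3L\sqrt b\qquad\text{for }0\le h\le16b.$$
The remaining $a$ form a set of length at most $CN^3\sqrt b$, and there we use the bound $N^2$ in (3.3). By (2.9), the mean in question is at most $CN^5\sqrt b\le Cb^{1/4}$. ∎

## 4. The character automorphic Bloch function

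Near any point of $\Omega$ choose branches of $k$ and $E$. For a low point $P_*$ let $n(P_*)$ be the order of $\partial_w\det(w-S)$ at $P_*$, and for a high point put $n(P_*)=0$. By (2.8) this does not depend on $b$. The sum of the $n(P_*)$ over $k_j$ equals $\nu_j$.

Let $G$ be the Green function of $\Omega$ and $G_{\mathbb D}$ that of the unit disc. Put
$$\mathcal G(P)=\sum_{P_*}n(P_*)G(P,P_*),\qquad g(k)=\sum_j\nu_jG_{\mathbb D}(e^{2\pi ik},e^{2\pi ik_j}).$$
The Lindelöf principle for the map $z:\Omega\to\mathbb D$, together with (A), gives
$$\sum_{P\text{ over }k}\mathcal G(P)\le g(k),\qquad\int_0^1g(a+ih)\,da=2\pi\sum_j\nu_j\min(h,\operatorname{Im}k_j)\xrightarrow[h\to0]{}0. \tag{4.1}$$

By (2.9), $\Pi(P)$ is meromorphic, with a pole of order at most $n(P_*)$ at $P_*$. Dividing $\Pi(P)f$, for a suitable $f$, by a power of the local parameter gives locally a holomorphic, nowhere zero family of eigenfunctions $\varphi(P)$. Define $\varphi^*$ by
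$$\Pi=\langle\,\cdot\,,\varphi^*\rangle\varphi .$$
Then $\overline{\varphi^*}$ is meromorphic with the same bound on its poles. When $(k,E)$ is replaced by $(k+m,E+n\omega)$, we multiply both $\varphi$ and $\varphi^*$ by $e_{-m,n}$. This leaves $\Psi$ unchanged. We write $\varphi(P,y)$ for the restriction to a fixed $y$, an element of $L^2(dx)$.

**Theorem 4.1.** *There is a Green potential $p$ on $\Omega$ such that $\varphi$ can be chosen locally with $\log\|\varphi\|=-p$. This choice is unique up to a unimodular constant. For it, and for every $y$,*
$$\|\varphi(P,y)\|\le1,\qquad\|\varphi^*(P,y)\|\le e^{\mathcal G(P)}. \tag{4.2}$$

Write $\Omega\simeq\mathbb C_+/\Gamma$. By uniqueness, the normalized function $\Psi=e^{ikx-iEy}\varphi$ continues to the universal cover, and
$$\Psi\circ\gamma=\alpha(\gamma)\Psi,\qquad\gamma\in\Gamma,$$
for a character $\alpha\in\Gamma^*$. The bounds (4.2) depend on the curve alone, which is why they will be uniform in time. The proof uses two lemmas.

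**Lemma 4.2.** *Let $f$ be subharmonic on $\Omega$ and bounded above on each set $\{\operatorname{Im}k\ge b\}$. Put $f^\#(k)=\sup_{P\text{ over }k}f^+(P)$. If $b^{-1}\int_{\Sigma_b}f^\#\to0$ as $b\to0$, then $f\le0$.*

*Proof.* Locally, $f^\#$ is a bounded supremum of countably many subharmonic functions: one for each unbranched sheet, and the maximum over the finitely many others. Its upper regularization is thus subharmonic and equal to it almost everywhere. It is $1$-periodic and bounded for large $h$, so it defines a nonnegative subharmonic function of $z$ in the whole unit disc. The circular means of this function increase with the radius and tend to zero. Hence it vanishes. ∎

**Lemma 4.3.** *Let $H(k)\varphi=E\varphi$ and $\|\varphi\|=1$. Put $\mu=\langle D\varphi,\varphi\rangle$ and $\sigma=\|(D-\mu)\varphi\|$. Then*
$$\operatorname{Im}E=2h(a+\mu),\qquad h\sigma\le C,\qquad|\langle u\varphi,\varphi\rangle|\le C\sigma,\qquad\sup_y\|\varphi(y)\|^2\le1+4\ell h\sigma .$$
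*For small $h$ we also have $\sigma\le C\log(1/h)$.*

*Proof.* The identity is the imaginary part of $\langle H\varphi,\varphi\rangle=E$. It shows that $n\omega+(m+k)^2-E$ has imaginary part $2h(m-\mu)$, so $2h\sigma\le\|u\varphi\|$.

Up to an error of norm $2\sigma$, the function $\varphi$ consists of the single $x$-mode nearest to $\mu$. Since $u$ has zero mean in $x$, this bounds $\langle u\varphi,\varphi\rangle$. The bound on the supremum follows from
$$\partial_y\|\varphi(y)\|^2=4h\langle(D-\mu)\varphi(y),\varphi(y)\rangle .$$

For the last claim we may assume $|a|\le1$. Apply (2.7) with $b=h/2$. Then $\varphi=We^Xv$, where $v$ is supported in one block. The operator norms satisfy $\|[D,W]\|\le C$ and $\|[D,e^X]\|\le CL$. So $\sigma\le\|(D-m)\varphi\|\le CL$ for any $m$ in that block. ∎

The lemma also applies to $\varphi^*$, because $\overline{\varphi^*}(-x,-y)$ is an eigenfunction for the potential $u(-x,-y)$ with the same $k$ and $E$.

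*Proof of Theorem 4.1.* The function $\log\|\Pi\|-\mathcal G$ is subharmonic on $\Omega$. It is bounded above on $\{\operatorname{Im}k\ge b\}$: use the bounds of Section 2 on the high sheets and for $\operatorname{Im}k>B$, and compactness on the rest. By Theorem 3.1 and Lemma 4.2 it is nonpositive. Locally,
$$0\le\mathcal G-\log\|\Pi\|=(-\log\|\varphi\|)+(\mathcal G-\log\|\varphi^*\|),$$
and both summands are superharmonic.

The Riesz measure of the first summand does not depend on the local choice of $\varphi$. It is dominated by the Riesz measure of a nonnegative superharmonic function, so it has a finite Green potential $p$. Now $\log\|\varphi\|+p$ is harmonic, and we remove it by multiplying $\varphi$ by a zero-free holomorphic function. Then
$$\|\varphi\|=e^{-p}\le1,\qquad\|\varphi^*\|=e^{p}\|\Pi\|\le e^{\mathcal G},$$
because $p\le\mathcal G-\log\|\Pi\|$ by the Riesz decomposition.

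Finally, fix $y$. The functions $\log\|\varphi(P,y)\|$ and $\log\|\varphi^*(P,y)\|-\mathcal G(P)$ are subharmonic on $\Omega$. By Lemma 4.3 they are at most $C$ everywhere, and at most $Ch\log(1/h)$ for small $h$. Lemma 4.2 gives (4.2). ∎

**Remark 4.4.** Let $0\le f\le\operatorname{Im}k$ be harmonic on $\Omega$. The Poisson representation in the half plane $\operatorname{Im}k>B$ gives $f=c\operatorname{Im}k+O(1)$ with $c\ge0$, and Lemma 4.2 gives $f=c\operatorname{Im}k$. So $\operatorname{Im}k$ is a minimal positive harmonic function. A critical point $P_*$ of it has multiplicity at most $n(P_*)$. Hence the convergence of $\mathcal G$ contains condition (A) in the form of [KY].

## 5. Proof of the main theorem (Theorem 1.4)

By Lemma 6.2, on each bounded time interval $u(t)$ stays in a bounded subset of some $\mathcal A_{\eta'}$. So Sections 2–4 apply, with constants locally uniform in $t$.

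### 5.1. Linearization of the flow

Equation (1.1) is the Lax equation $[\partial_t-i\mathcal L,H(k)]=0$, where
$$\mathcal L=4(D+k)^3+3\big(u(D+k)+(D+k)u\big)-3\partial_x^{-1}u_y .$$
A simple eigenvalue satisfies $\dot E=i\langle[\mathcal L,H]\varphi,\varphi^*\rangle=0$. Thus $\det(w-S(k))$ and $w_m(k)$ are independent of $t$ for $\operatorname{Im}k>B$, and hence in all of $\mathcal D_b$. It follows that $\mathcal X$, $\Omega$, $\mathcal G$ and $g$ are conserved.

Fix an eigenvalue $E_*$ of $H(k_*)$. For $k$ near $k_*$, let $\mathcal P_t(k)$ be the Riesz projection for the eigenvalues near $E_*$. Its range consists of smooth functions and depends smoothly on $t$. This range is the kernel of a polynomial in $H(k)$ whose coefficients do not depend on $t$. So $\partial_t-i\mathcal L$ acts on sections of this finite rank bundle.

Solving the resulting linear ordinary differential equation gives isomorphisms
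$$\Phi_t(k):\operatorname{Ran}\mathcal P_0(k)\to\operatorname{Ran}\mathcal P_t(k).$$
They are holomorphic in $k$ and carry eigenfunctions to eigenfunctions with the same eigenvalue. Let $\varphi_0$ be normalized at time $0$, and put $\tilde\varphi_t=\Phi_t\varphi_0$.

**Proposition 5.1.** *There is a holomorphic function $\Theta$ on the universal cover of $\Omega$, with real periods $\theta(\gamma)=\Theta\circ\gamma-\Theta$, such that $\varphi_t=e^{it\Theta}\tilde\varphi_t$ is normalized for every $t$. Consequently $\alpha_t=\alpha_0e^{it\theta}$.*

*Proof.* We have $\operatorname{Im}\mathcal L=12h(D+a)^2-4h^3+6hu$. By Lemma 4.3,
$$\partial_t\log\|\tilde\varphi_t\|=4h^3-\frac{3(\operatorname{Im}E)^2}{h}-12h\sigma^2-6h\frac{\langle u\tilde\varphi_t,\tilde\varphi_t\rangle}{\|\tilde\varphi_t\|^2}.$$
The first two terms do not depend on $t$. Let $\rho_t$ be the integral of the last two from $0$ to $t$. By the same lemma, $\rho_t$ is bounded on $\Omega$ and tends to zero uniformly as $h\to0$.

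Let $p_t$ be the Green potential of Theorem 4.1 at time $t$. The function $\beta_t=\log\|\tilde\varphi_t\|+p_t$ is single-valued and harmonic on $\Omega$, and
$$\beta_t-t\beta_1=\rho_t-t\rho_1+p_t-tp_1+(t-1)p_0 .$$
Put $p=p_t+|t|p_1+|t-1|p_0$. Lemma 4.2, applied to $|\beta_t-t\beta_1|-p$, gives $|\beta_t-t\beta_1|\le p$. A subharmonic minorant of a Green potential is nonpositive, so $\beta_t=t\beta_1$. Choose $\Theta$ with $\operatorname{Im}\Theta=\beta_1$. ∎

At singular points of $\mathcal X$ the character must be supplemented by local data, as is usual for singular spectral curves (compare [SW]).

Let $E_*$ be a multiple eigenvalue of $H(k_j)$. Let $\mathcal O$ be the direct sum of the rings of holomorphic germs at the finitely many points of $\Omega$ corresponding to $(k_j,E_*)$. Near these points use the branches of $(k,E)$ close to $(k_j,E_*)$, and fix once and for all lifts to the universal cover.

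Let $\mathcal V_t$ be the subspace of the finite dimensional space $\mathcal O/(k-k_j)^{\nu_j}\mathcal O$ formed by those $F$ for which
$$\sum_{P\text{ over }k}F(P)\langle f,\varphi_t^*(P)\rangle\quad\text{is holomorphic at }k_j\text{ for all }f\in L^2. \tag{5.1}$$
The sum runs over the points $P$ near the chosen ones. The definition makes sense because $(k-k_j)^{\nu_j}\varphi_t^*$ is bounded. Condition (5.1) then also holds for $f$ depending holomorphically on $k$.

Since $\sum\Pi(P)=\mathcal P_t(k)$ is holomorphic,
$$\langle\varphi_t(\cdot),f'\rangle\in\mathcal V_t\qquad\text{for all }f'\in L^2. \tag{5.2}$$
Moreover, $\langle f,\varphi_t^*\rangle=e^{-it\Theta}\langle\Phi_t^{-1}\mathcal P_tf,\varphi_0^*\rangle$, and therefore
$$\mathcal V_t=e^{it\Theta}\mathcal V_0. \tag{5.3}$$

Take one such space for each multiple multiplier over each $k_j$, and put
$$\xi(t)=\big(\alpha_t,(\mathcal V_t)\big).$$
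This is a point in the product of $\Gamma^*$ and countably many Grassmannians, which is a compact metrizable space.

### 5.2. Uniqueness

**Theorem 5.2.** *If $\xi(t_i)$ and $\xi(t'_i)$ converge to the same limit, then $\|u(t_i)-u(t'_i)\|\to0$.*

*Proof.* It suffices to prove this along a subsequence. In this proof constants are independent of $t$.

*Step 1: limits.* By Lemma 6.1 and (4.2),
$$\|u\varphi_t\|\le\|u\|_{L^2_yL^\infty_x}\le C\|u_x\|\le C. \tag{5.4}$$
By the eigenvalue equation, $\{\varphi_t(P)\}_{t\in\mathbb R}$ is therefore precompact in $L^2$. The same holds for $\varphi_t^*(P)$ away from the poles of $\mathcal G$. By Montel's theorem we may assume that
$$\varphi_{t_i}\to\varphi,\quad\varphi^*_{t_i}\to\varphi^*,\qquad\varphi_{t'_i}\to\psi,\quad\varphi^*_{t'_i}\to\psi^*$$
locally uniformly on the universal cover, away from those poles in the case of the starred functions.

The two limit systems have the same character. Each satisfies (4.2) for almost every $y$. For $P,P'$ over a noncritical $k$ we have
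$$\langle e_{0n}\varphi(P),\varphi^*(P')\rangle=\delta_{n0}\delta_{PP'},$$
and likewise for $\psi$. So the systems are biorthogonal in $L^2(dx)$ for almost every $y$.

*Step 2: a Bessel bound.* Fix such $k$ and $y$. By (4.1) and (4.2),
$$\sum_{P\text{ over }k}\|\varphi(P,y)-\varphi^*(P,y)\|^2\le\sum_P\big(e^{2\mathcal G(P)}-1\big)\le e^{2g(k)}-1=:\varepsilon(k)^2 .$$
For finite sums $v=\sum c_P\varphi(P,y)$ and $v^*=\sum c_P\varphi^*(P,y)$ we obtain
$$\|v\|^2=\|c\|^2+\langle v,v-v^*\rangle\le\|c\|^2+\varepsilon\|c\|\,\|v\|.$$
So $\|v\|\le(1+\varepsilon)\|c\|$, and symmetrically for $v^*$. Integrating in $y$, we see that $\{e_{0n}\varphi(P)\}_{P,n}$ and the three analogous families are Bessel sequences in $L^2(\mathbb T^2)$, with synthesis operators of norm at most $1+\varepsilon$.

*Step 3: the sum over sheets.* For noncritical $k$ define an operator $T(k)$ by
$$\langle T(k)f,f'\rangle=\sum_{P\text{ over }k}\ \sum_n\langle f,e_{0n}\psi^*(P)\rangle\langle e_{0n}\varphi(P),f'\rangle .$$
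The inner sum does not depend on the branch of $E$. It does not depend on the lift of $P$ either, because the two characters coincide. By Step 2 the series converges absolutely, and all its partial sums are at most $(1+\varepsilon)^2\|f\|\,\|f'\|$. Hence $T$ is holomorphic off the critical values.

Near a critical value, group the terms according to the limiting eigenvalue. A simple eigenvalue gives a holomorphic term. For a multiple one, let $\mathcal V$ be the common limit of $\mathcal V_{t_i}$ and $\mathcal V_{t'_i}$. Passing to the limit in (5.2) along $t_i$ gives $\langle e_{0n}\varphi,f'\rangle\in\mathcal V$. Passing to the limit in (5.1) along $t'_i$ shows that (5.1) holds for $\psi^*$ and every $F\in\mathcal V$.

So each group is holomorphic. By the maximum principle, $T$ is holomorphic in $\mathbb C_+$ and bounded in each half plane $\operatorname{Im}k\ge b$.

The function $\log\|T\|$ is subharmonic, and
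$$\log\|T\|\le2\log(1+\varepsilon)\le C(g+\sqrt g).$$
Apply the Poisson inequality in $\operatorname{Im}k>b$ and let $b\to0$. By (4.1) and the periodicity of $g$, we get $\|T(k)\|\le1$.

The operator $T(k)$ maps $e_{0n}\psi(P)$ to $e_{0n}\varphi(P)$. Exchanging the two sequences gives a contraction in the opposite direction. So the two families have the same Gram matrix. In the coordinate $k$ on the half plane $\operatorname{Im}k>B$, with one fixed lift, this gives
$$\langle e_{mn}\varphi(k+m),\varphi(k)\rangle=\langle e_{mn}\psi(k+m),\psi(k)\rangle,\qquad m,n\in\mathbb Z. \tag{5.5}$$

*Step 4: recovering the potential.* Let $h\to\infty$ with $a$ bounded. The eigenvalue equation reads
$$\big(n\omega+m^2+2mk+k^2-E(k)\big)\hat\varphi_t(m,n)=-\widehat{u\varphi_t}(m,n).$$
For $m\ne0$ the factor on the left has modulus at least $h$, by (1.2). So by (5.4) the part of $\varphi_t$ with $m\ne0$ has norm $O(1/h)$.

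Only this part contributes to $\widehat{u\varphi_t}(0,n)$. For $m=0$ and $n\ne0$ the factor has modulus at least $\omega|n|/2$. Hence
$$\|\varphi_t(k)-c_t(k)\|\le C/h,\qquad c_t(k)=\hat\varphi_t(0,0).$$
Substituting back, for fixed $m\ne0$ and $n$ we get
$$\hat\varphi_t(m,n)=-\frac{c_t(k)\,\hat u(t;m,n)}{2imh}+O(h^{-2}).$$
The function $c_t$ is holomorphic and bounded by $1$ in the half plane, so $c_t(k+m)-c_t(k)=O(1/h)$. Also $\|\varphi_t\|\ge e^{-g}\ge c$. It follows that
$$\overline{\hat u(t;m,n)}=imh\,\frac{\langle e_{mn}\varphi_t(ih+m),\varphi_t(ih)\rangle}{\|\varphi_t(ih)\|^2}+O(1/h),$$
uniformly in $t$.

By (5.5), $\limsup_i|\hat u(t_i;m,n)-\hat u(t'_i;m,n)|\le C_{mn}/h$ for all large $h$, so this limit is zero. The orbit is precompact in $L^2$ by Lemma 6.1, and the theorem follows. ∎

### 5.3. Proof of (i) and (ii)

By Theorem 5.2, the map $\xi(t)\mapsto u(t)$ is well defined and uniformly continuous. It extends to a continuous map $\mathcal U$ from the closure of $\xi(\mathbb R)$ to $L^2$.

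By (5.3), the Plücker vector of each $\mathcal V_t$ has the form $e^{tY}v$ for a constant matrix $Y$. The Jordan decomposition gives, as $t\to+\infty$,
$$e^{tY}v=t^qe^{\lambda t}\Big(\sum_je^{i\mu_jt}v_j+o(1)\Big),$$
where $\lambda,\mu_j$ are real and the $v_j$ are linearly independent. Thus $\mathcal V_t$ approaches a quasi-periodic curve in projective space.

Together with $\alpha_t$, these curves form an almost periodic function $\xi_+$ with $\operatorname{dist}(\xi(t),\xi_+(t))\to0$. Choose $t_i\to+\infty$ so that $\xi_+(\cdot+t_i)\to\xi_+$ uniformly. Then $\xi(t+t_i)\to\xi_+(t)$ locally uniformly, so $\xi_+$ takes values in the closure of $\xi(\mathbb R)$.

Put $u_+=\mathcal U\circ\xi_+$. This function is almost periodic, and $\|u(t)-u_+(t)\|\to0$. It is a locally uniform $L^2$ limit of the solutions $u(\cdot+t_i)$, so it solves (1.1). The case $t\to-\infty$ is the same. This proves (i).

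Each $\mathcal V_0$ is invariant under multiplication by holomorphic functions of $k$. It is also invariant under multiplication by $E$, since
$$E\langle f,\varphi_0^*\rangle=\langle H(k)\mathcal P_0(k)f,\varphi_0^*\rangle .$$
At a nonsingular point of $\mathcal X$, every element of $\mathcal O$ is a polynomial in $E$ with coefficients holomorphic in $k$, by Weierstrass division. So (5.3) gives $\mathcal V_t=\mathcal V_0$ there. If $\mathcal X$ is nonsingular, only the coordinate $\alpha_t$ of $\xi(t)$ moves. This proves (ii). ∎

### 5.4. Proof of (iii)

Near a point $(k_*,E_*)$ the curve is given by $F=0$, where $F(k,E)$ is the determinant of $E-H(k)$ on the range of the Riesz projection. This function depends holomorphically on $k$, $E$ and complex perturbations of $u$. Since $\delta\not\equiv0$, the singular points are exactly the solutions of $F=F_k=F_E=0$, and they are isolated.

By Section 2, the singular points with $\operatorname{Im}k\ge b$ lie in a compact set of points $(z,w)$, uniformly for bounded $\|u\|_\eta$. So the potentials without such points form an open set. By Baire's theorem it remains to prove that this set is dense.

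Let $(k_*,E_*)$ be a singular point for $u$. Let $v_1,v_2,\dots$ be a basis of the real trigonometric polynomials with zero mean in $x$. For the potentials $u+\sum_{i\le q}\lambda_iv_i$, the singular points near $(k_*,E_*)$ form a germ of an analytic set in the variables $(k,E,\lambda)$. Its projection to $\lambda\in\mathbb C^q$ is finite, so the image is an analytic germ.

We claim that this germ is proper for some $q$, and hence for all larger $q$. The real points of a proper analytic germ are nowhere dense, and only finitely many singular points are involved. So the claim implies density.

Suppose the claim is false. Then for each $q$ there are open sets of $\lambda$, arbitrarily close to $0$, on which a singular point $(k(\lambda),E(\lambda))$ is holomorphic and $\dim\ker(H-E)$ is constant. At such $\lambda$ there are unit vectors $\varphi\in\ker(H-E)$ and $\chi\in\ker(H-E)^*$ with
$$\langle\varphi,\chi\rangle=\langle(D+k)\varphi,\chi\rangle=0. \tag{5.6}$$
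Indeed, if the kernel is one-dimensional, the Lyapunov–Schmidt reduction shows that these two numbers are nonzero multiples of $F_E$ and $F_k$. If its dimension is at least two, represent the two forms by square matrices. Choose $\varphi$ in the kernel of a singular nontrivial linear combination of them. The two images of $\varphi$ are then linearly dependent, and we choose $\chi$ orthogonal to both.

Extend $\varphi$ holomorphically in $\lambda$, differentiate $(H-E)\varphi=0$ in $\lambda_i$, and pair with $\chi$. By (5.6) we obtain $\langle v_i\varphi,\chi\rangle=0$ for $i\le q$.

Let $\lambda\to0$ and then $q\to\infty$. By compactness we get unit eigenfunctions $\varphi$ of $H(k_*)$ and $\chi$ of its adjoint, with eigenvalues $E_*$ and $\overline{E_*}$, such that $\langle\varphi,\chi\rangle=0$ and $\langle v_i\varphi,\chi\rangle=0$ for all $i$. Also $\langle e_{0n}\varphi,\chi\rangle=0$ for $n\ne0$, because $e_{0n}\varphi$ has a different eigenvalue. Thus $\varphi\bar\chi\equiv0$.

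On the other hand, $\varphi=We^Xv$, where $v$ is a nonzero solution of a finite linear system of differential equations in $y$. The matrices $W$ and $e^X$ are invertible and decay exponentially off the diagonal. So for each $y$ the function $\varphi(\cdot,y)$ is real analytic and not identically zero. The same holds for $\chi$, by the observation after Lemma 4.3. This contradicts $\varphi\bar\chi\equiv0$. ∎

## 6. Appendix: two a priori bounds

Both lemmas are standard. For the first see [C]; the second is of the type proved in [BB]. Let $u$ be as in Theorem 1.4.

**Lemma 6.1.** *Put $\varkappa^2=m^2+n^2/m^2$. Then $\|\varkappa\hat u(t)\|_{\ell^2}$ is bounded on $\mathbb R$. In particular, the orbit is precompact in $L^2$.*

*Proof.* The quantities
$$\int u^2\qquad\text{and}\qquad\int\Big(\tfrac12u_x^2+\tfrac32(\partial_x^{-1}u_y)^2+u^3\Big)$$
are conserved. There are $O(\rho^3)$ pairs $(m,n)$, $m\ne0$, with $\varkappa\le\rho$, so $\varkappa^{-3/5}\in\ell^6$. The Hausdorff–Young and Hölder inequalities give
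$$\|u\|_{L^3}^3\le C\|\varkappa^{3/5}\hat u\|_{\ell^2}^3\le C\|u\|^{6/5}\|\varkappa\hat u\|_{\ell^2}^{9/5}.$$
Since $9/5<2$, the bound follows. ∎

**Lemma 6.2.** *For every $T$ there is $\eta'>0$ such that $\sup_{|t|\le T}\|u(t)\|_{\eta'}<\infty$.*

*Proof.* We treat $0\le t\le T$. Put $X_p=\max_{|\beta|=p}\|\partial^\beta u\|_{H^2}$. The linear part of (1.1) is a skew-adjoint Fourier multiplier, and $H^2(\mathbb T^2)$ is an algebra. Leibniz' rule, with integration by parts in the term of highest order, gives for $p\ge2$ and almost every $t$
$$\dot X_p\le CpX_p+C\sum_{j=2}^{p-1}\binom pjX_jX_{p+1-j}.$$
Here $C$ depends only on a fixed Sobolev norm of $u$ on $[0,T]$.

Let $a_p=(p-1)!\,p^{-2}(\rho e^{C't})^{p-1}$, with $\rho$ so large that $X_p(0)\le a_p(0)$ for all $p\ge2$. Then
$$\sum_{j=2}^{p-1}\binom pja_ja_{p+1-j}=p!\,(\rho e^{C't})^{p-1}\sum_{j=2}^{p-1}\frac1{j^3(p+1-j)^2}\le Cpa_p .$$
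Since $\dot a_p=C'(p-1)a_p$, for large $C'$ induction on $p$ and the comparison principle give $X_p\le a_p$ on $[0,T]$. This implies a uniform exponential decay of the Fourier coefficients. ∎
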